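\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\h}{\widehat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Manin--Mumford and Bogomolov for general polynomial maps]{The dynamical Manin--Mumford and Bogomolov conjectures for general polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
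Let $k,d\geq2$ and let $f:\A^k\to\A^k$ be a polynomial map of degree $d$. We prove that if $f$ lies in a certain dense Zariski open set, then every proper subvariety of $\A^k$, of any dimension and degree, contains only finitely many preperiodic points. Over number fields, the same holds for points of sufficiently small canonical height.
\end{abstract}

\maketitle

\section{Introduction}
Let $k,d\geq2$ and let $\Poly$ be the variety of polynomial maps $f:\A^k\to\A^k$ of degree $d$ which extend to endomorphisms of $\P^k$. It is a dense open subset of the space of all polynomial maps of degree at most $d$. In this paper we prove the dynamical Manin--Mumford and Bogomolov conjectures on $\A^k$ for a Zariski open set of such maps.

\begin{theorem}\label{MM}
There is a dense Zariski open set $\U\subset\Poly$, defined over $\Q$, such that for every $f\in\U(\C)$, every proper subvariety of $\A^k_\C$ contains only finitely many preperiodic points of $f$.
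\end{theorem}

Zhang \cite{Zha95,Zha06} conjectured that for a polarized endomorphism, a subvariety with a dense set of preperiodic points is preperiodic. The statement was corrected in \cite{GTZ11,GhT21} by allowing a larger class of special subvarieties. It is known for abelian varieties \cite{Ray83} and for $(\P^1)^k$ \cite{GNY18}. Fakhruddin \cite{Fak14} proved it for endomorphisms of $\P^k$ with algebraically independent coefficients, a hypothesis which no map over a number field satisfies. For $f\in\Poly$ and $k=2$, Dujardin--Favre--Ruggiero \cite{DFR23} proved it for curves having a point at infinity which is not eventually superattracting.

The closest result in higher dimension is due to Gauthier--Taflin \cite{GaT26}, who build on \cite{GTV23}. For each $D$, they find a dense open set $\U_D\subset\Poly$ and hypersurfaces $\mathcal H_D(f)$, $f\in\U_D$, such that a proper subvariety of degree $D$ has boundedly many preperiodic points outside $\mathcal H_D(f)$. They expect that the hyperplane at infinity can serve as $\mathcal H_D(f)$, and in particular that it contains all special subvarieties of positive dimension and degree $D$. Theorem \ref{MM} proves this last statement, on an open set independent of $D$. It does not give their uniform bound on the number of points.

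Over $\Qb$ we obtain a stronger statement, involving the canonical height $\h_f$.

\begin{theorem}\label{Bog}
Let $f\in\U(\Qb)$ and let $Y\subsetneq\A^k$ be a subvariety over $\Qb$. There exists $\eps>0$ such that $\{x\in Y(\Qb):\h_f(x)\leq\eps\}$ is finite.
\end{theorem}

The Bogomolov conjecture was proven for abelian varieties in \cite{Ull98,Zha98}, and \cite{GNY18,DFR23} contain its analogues in their settings. By Yuan's theorem \cite{Yua08}, we get equidistribution with no genericity assumption on the points.

\begin{corollary}
Let $K$ be a number field and $f\in\U(K)$. If $x_n\in\A^k(\overline K)$ are distinct and $\h_f(x_n)\to0$, then at every place of $K$ the Galois orbits of $x_n$ equidistribute to the equilibrium measure of $f$.
\end{corollary}

We make no claim about maps outside $\U$ or about subvarieties of the hyperplane at infinity, and our construction of $\U$ is not effective.

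As in \cite{DFR23}, height zero forces a Monge--Amp\`ere measure to vanish on the basin of infinity, and we compare the subvariety with the stable curves at infinity studied in \cite{BJ00}. We do not show that the subvariety contains a stable curve. We show that limits of tangent planes of its iterates contain the stable direction. An auxiliary polynomial, in the spirit of \cite{Bos01}, turns this into an algebraic equation which is independent of the subvariety. For a general map, no orbit of tangent planes along a wandering point satisfies this equation half of the time.

\section{Heights and level measures}

In this section we fix notation and derive some inequalities for subvarieties of height zero. We refer to \cite{CLT09,Zha95} for heights and to \cite{Dem93} for Monge--Amp\`ere operators. We fix an embedding $\Qb\subset\C$.

Let $H\simeq\P^{k-1}$ be the hyperplane at infinity and $\pi:\A^k\setminus\{0\}\to H$ the projection. For $f\in\Poly$, let $f_+$ be its homogeneous part of degree $d$ and $f_\infty$ the induced endomorphism of $H$. The top homogeneous part of $\Delta_n:=\det Df^n$ is $J_n:=\det Df_+^n$, and $\{J_n=0\}$ is the critical set of $f_\infty^n$. Given $0<q<k$, let $\Gr$ be the Grassmannian of $q$-planes in $k$-space. We set $\wt f(x,\tau)=(f(x),Df(x)\tau)$ whenever $Df(x)$ is injective on $\tau\in\Gr$.

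Let $Y\subset\A^k$ be irreducible of dimension $q$ and put $Y_n=f^n(Y)$. Choose a polynomial $q$-vector field $\tau_0$, of degree $e_0$, spanning $\bigwedge^qTY$ at a general point of $Y$. Since $f^n|_Y$ is generically an immersion, $\tau_n:=(\bigwedge^qDf^n)\tau_0$ generically spans $\bigwedge^qTY_n$, and
\begin{equation}\label{tau}
\deg\tau_n\leq qd^n+e_0.
\end{equation}
Write the pullback of $H$ to the normalization of $\overline Y$ as $\sum m_EE$. We call the $E$ boundary divisors. Their weights $\theta_E=m_E\deg E/\deg Y$ are positive and have sum $1$. For a polynomial $Q$, put
$$\deg_{E,n}Q=-\frac{\operatorname{ord}_E(Q\circ f^n)}{m_Ed^n}\in[-\infty,\deg Q],\qquad o_n(Q)=\deg Q-\sum_E\theta_E\deg_{E,n}Q.$$
If $Q|_{Y_n}\neq0$ and $Z$ is its divisor of zeros on the affine variety $Y_n$, the projection formula gives
\begin{equation}\label{degree}
\sum_E\theta_E\deg_{E,n}Q=\deg Z/\deg Y_n\geq0.
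\end{equation}

Now assume that $f$ and $Y$ are defined over a number field $K\ni\sqrt{-1}$. Put $n_w=[K_w:\Q_w]/[K:\Q]$ and let $v_0$ be the place given by $K\subset\C$. Define
$$G_w=\lim d^{-n}\log^+|f^n|_w,\qquad G^+_w=\lim d^{-n}\log|f_+^n|_w.$$
Then $G_w^+-G_w$ is bounded above and tends to $0$ at infinity. It is nonpositive for $w$ outside a finite set $S\ni v_0$. Hence
$$\alpha(s):=\max_{w\in S}\,\sup\big(G_w^+-\max(G_w,s)\big)^+\longrightarrow0\qquad(s\to\infty).$$
The functions $G_w$ define the canonical metrized bundle $\Lb$ on $\mathcal O_{\P^k}(1)$. On $H$, a form $Q$ of degree $e$ has norm $\|Q\|_w=|Q|_w\exp(-eG^+_w)$. Let $\mu$ be the equilibrium measure of $f_\infty$ on $H(\C)$. We will use the following facts.

\begin{enumerate}
\item[(a)] \cite[Th\'eor\`eme 4.1]{CLT09} For semipositive $\Lb_0,\dots,\Lb_q$ and a section $\sigma$ of $L_0$ which is nonzero on $\overline Y$, the integrals below are finite and
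$$\Lb_0\cdots\Lb_q\cdot\overline Y=\Lb_1\cdots\Lb_q\cdot\operatorname{div}(\sigma|_{\overline Y})-\sum_wn_w\int_{\overline Y}\log\|\sigma\|_w\,c_1(\Lb_1)\cdots c_1(\Lb_q).$$
These measures give no mass to proper subvarieties. They depend locally on the metrics, also at finite places \cite{CLD12,Vil21}.
\item[(b)] \cite[Theorem 1.10]{Zha95} Every subvariety has nonnegative height for $\Lb$. We have $\Lb^{q+1}\cdot\overline Y=0$ if and only if the points with $\h_f\leq\eps$ are dense in $Y$ for all $\eps>0$. We then say that $Y$ has height zero. In this case so does every $Y_n$.
\item[(c)] \cite[Lemma 3.3 and proof of Theorem 3.1]{Yua08} For a smooth real function $\phi$ on $H(\C)$ and $\eps>0$, there are $\eta>0$ and a nonzero form $Q$ over $K$ of positive degree such that, on $H$,
$$\log\|Q\|_{v_0}\leq\eta\Big(\phi-\int\phi\,d\mu+\eps\Big),\qquad\|Q\|_w\leq1\quad(w\neq v_0).$$
\end{enumerate}

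Write $G=G_{v_0}$. On $\C^k$ we define, for $s\geq0$,
$$\Theta_n=\frac{(dd^cG)^{q-1}\wedge[Y_n]}{\deg Y_n},\qquad\nu_{n,s}=dd^c\max(G,s)\wedge\Theta_n.$$
The $\nu_{n,s}$ are probability measures, and $G\circ f=d\cdot G$ gives $f_*\nu_{n,s}=\nu_{n+1,ds}$.

\begin{proposition}\label{arith}
Assume that $Y$ has height zero. Then $\nu_{n,s}$ is supported on $\{G=s\}$. If $Q$ is a form of degree $e$ over $K$ with $Q|_{Y_n}\neq0$ and $\|Q\|_w\leq1$ on $H$ for all $w\neq v_0$, then
$$\int(\log|Q|-eG)\,d\nu_{n,s}\geq-C\big(s\,o_n(Q)+e\,\alpha(s)\big),$$
where $C$ depends only on $K$ and $S$.
\end{proposition}

\begin{proof}
Apply (a) to $\Lb^{q+1}\cdot\overline Y_n=0$ and the section defining $H$, whose norm is $\exp(-G_w)$. All terms are nonnegative. So $\overline Y_n\cdot H$ has height zero, and at each place the measure $c_1(\Lb)^q$ on $\overline Y_n$ is supported on $\{G_w=0\}$.

Let $\Lb_s$ be obtained by replacing $G_w$ with $\max(G_w,s)$ for $w\in S$. It is semipositive and agrees with $\Lb$ on $H$. By locality, for $w\in S$ the measure $c_1(\Lb_s)c_1(\Lb)^{q-1}$ on $\overline Y_n$ is supported on $\{G_w=s\}$. Put $n_S=\sum_{w\in S}n_w$. Using the same section, we find
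$$\Lb_s^2\,\Lb^{q-1}\cdot\overline Y_n=s\,n_S\deg Y_n,\qquad\Lb_s\,\Lb^{q-1}\cdot\overline Z\geq s\,n_S\deg Z$$
for every subvariety $Z\subset\A^k$ of dimension $q-1$. Now compute the first number with the section $Q$ of $\Lb_s^{\otimes e}$. The components of its divisor in $H$ have nonnegative height, so \eqref{degree} yields
$$\sum_wn_w\int_{\overline Y_n}\log\|Q\|_{\Lb_s,w}\frac{c_1(\Lb_s)c_1(\Lb)^{q-1}}{\deg Y_n}\geq-s\,n_S\,o_n(Q).$$
The integrand is at most $e\,\alpha(s)$ for $w\in S\setminus\{v_0\}$ and at most $0$ for $w\notin S$.
\end{proof}

Let $g_0=\frac12\log(1+|x|^2)$, $\omega=dd^cg_0$ and $g_i=d^{-i}g_0\circ f^i$. Recall that $G-g_i$ extends continuously to $\P^k$ and is $O(d^{-i})$.

\begin{proposition}\label{jensen}
Assume that $Y$ has height zero.
\begin{enumerate}
\item Let $u\leq eG+O(1)$ be plurisubharmonic on $\C^k$ and integrable for the $\nu_{n,s}$. Then $0\leq\int u\,d\nu_{n,s'}-\int u\,d\nu_{n,s}\leq e(s'-s)$ for $0\leq s\leq s'$.
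\item There is $C$ independent of $n$ and $i$ such that
$$\int_{\{G\geq1\}}(f^i)^*\omega\wedge\Theta_n\leq C,\qquad\int d(G-g_i)\wedge d^c(G-g_i)\wedge\Theta_n\leq Cd^{-i}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By truncation we may assume $u$ locally bounded. Integration by parts gives the Lelong--Jensen formula
$$\int u\,d\nu_{n,s'}-\int u\,d\nu_{n,s}=\int\big(\max(G,s')-\max(G,s)\big)\,dd^cu\wedge\Theta_n.$$
Dividing by $s'\to\infty$ shows that $dd^cu\wedge\Theta_n$ has mass at most $e$, and (1) follows. For $u=g_i$ and $s=0$, the left side is $s'+O(d^{-i})$, while the right side is at most $s'-\int\min(G,s')\,dd^cg_i\wedge\Theta_n$. Taking $s'=1$ gives the first bound in (2). Integrating by parts on $\P^k$ bounds the second integral by $2\|G-g_i\|_\infty$.
\end{proof}

\section{Upper bound for returns of tangent planes}

In this section we show that, for a general map, orbits of tangent planes cannot return too often to a given hypersurface. We will use the following bound of Dinh--Yap \cite[Proposition 3.1]{DY25}. If $g$ is an endomorphism of $\P^m$ of degree $d$ and $Z$ is a subvariety of dimension $r$, then uniformly in $a\in\P^m$,
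\begin{equation}\label{bezout}
\#\{x\in Z:g^n(x)=x\}=O(d^{rn}),\qquad\#(Z\cap g^{-n}(a))=O(d^{rn}).
\end{equation}
We also need a form of the Noetherian recurrence argument of \cite{Gig14,BGT15}.

\begin{proposition}\label{noeth}
Let $V$ be a variety over $\Qb$ and $\Phi$ a morphism from an open subset of $V$ to $V$. Take a sequence of finite orbit segments of complex points in this open set, with lengths tending to infinity. For $W\subset V$ closed over $\Qb$, let $m(W)$ be the limit, along a fixed nonprincipal ultrafilter, of the proportion of time spent in $W$. If $m(W')>0$, then there is an irreducible $W$ with periodic generic point such that $m(W)>0$ and $\dim W\leq\dim W'$.
\end{proposition}

\begin{proof}
Take an irreducible $W_0$ of minimal dimension with $m(W_0)>0$, and let $W_{j+1}$ be the closure of the image of $W_j$. Then $m(W_{j+1})\geq m(W_j)$, so all $W_j$ have the same dimension. By minimality, two distinct $W_j$ meet in a set with $m=0$. As $m\leq1$, there are only finitely many $W_j$.
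\end{proof}

\begin{proposition}\label{returns}
Let $\mathcal H\subsetneq\Poly\times\A^k\times\Gr$ be closed over $\Qb$. For all $f\in\Poly(\Qb)$ in some dense Zariski open set, the following holds. If $x\in\C^k$ is not preperiodic and the $\wt f$-orbit of $(x,\tau)$ is defined, then $\{n:(f,\wt f^n(x,\tau))\in\mathcal H\}$ has upper density less than $1/2$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples $f$ with only finitely many terms in each proper closed subset of $\Poly$. Choose longer and longer segments of the corresponding orbits which spend a quarter of their time in $\mathcal H$, and apply Proposition \ref{noeth} to $\Phi(f,x,\tau)=(f,\wt f(x,\tau))$. We get an irreducible proper closed set $\mathcal W$, of some period $p$, with $m(\mathcal W)>0$. It dominates $\Poly$ and lies in no set $\{f^n(x)=x\}$. We will reach a contradiction by studying its fibre over a convenient generic point of $\Poly$.

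\emph{A generic map.} Take $g\in\Poly(\C)$ and $B\in\mathrm{GL}_k(\C)$ whose coefficients, all together, are algebraically independent. Let $\K$ be the completed algebraic closure of $\C((1/\lambda))$. Then $f=\lambda Bg\in\Poly(\K)$ has algebraically independent coefficients. The map $g$ has $d^k$ simple zeros $z\in\C^k$. Put $A_z=B\,Dg(z)$. There are two zeros $z_*,z'_*$ for which $Dg(z_*)^{-1}Dg(z'_*)$ is not scalar, because this holds for $(x_1^d-1,\dots,x_k^d-1)$.

By Hensel's lemma, $f$ maps the closed ball of radius $|\lambda|^{-1}$ around each $z$ bijectively onto the unit ball. For $x\neq y$ in this ball, $\lambda^{-1}Df(x)$ reduces to $A_z$ and
\begin{equation}\label{hensel}
|f(x)-f(y)-\lambda A_z(x-y)|<|\lambda||x-y|.
\end{equation}
Points outside these balls escape to infinity. So the set $\Lambda\subset\K^k$ of points with bounded orbit is compact, and itineraries identify it with the full shift on the zeros of $g$. It has $d^{kn}$ points fixed by $f^n$, so it is Zariski dense by \eqref{bezout} and the Lefschetz principle. For a word $\mathbf a=z_0\cdots z_{n-1}$, put $A_{\mathbf a}=A_{z_{n-1}}\cdots A_{z_0}$.

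Let $W\subset\A^k_\K\times\Gr$ be the fibre of $\mathcal W$ and $Z\subset\A^k_\K$ its projection. Then $Z$ is closed and pure-dimensional, and $f^p(Z)\subset Z$. If $Z$ were finite, one of its points would be periodic and $\mathcal W$ would lie in some $\{f^n(x)=x\}$. So $\dim Z>0$.

\emph{The case $\dim Z<k$.} The map $f_\infty$ has algebraically independent coefficients, so its proper periodic subvarieties are points \cite[Theorem 1.2]{Fak14}. Considering $\overline Z\cap H$, we see that $Z$ is a curve. It has a periodic component, and so infinitely many periodic points \cite[Theorem 5.1]{Fak03}. Hence there are $y_j\to y$ in $Z\cap\Lambda$ with $y_j\neq y$. Projection from $y$ extends to the normalization of $Z$. After extraction, the directions of $y_j-y$ therefore converge and all have the same reduction $\xi\in\P^{k-1}(\C)$.

If $\mathbf a$ is the longest common prefix of the itineraries of $y_j$ and $y$, then by \eqref{hensel} $A_{\mathbf a}\xi$ is the direction of a difference of two distinct zeros of $g$. Using prefixes of two different lengths, we get a nonempty word $\mathbf b$ and two such differences $v,v'$ with $A_{\mathbf b}v\wedge v'=0$. As $B$ is generic over $\overline{\Q(g)}$, this identity holds for every matrix $B$. But for a general $B$ of rank one, $A_{\mathbf b}v$ spans the image of $B$, a contradiction.

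\emph{The case $Z=\A^k$.} For $e$ large and $x$ in a dense open set $\Omega$, the sections vanishing on the fibre $W_x$ form a nonzero proper subspace $I_x\subset H^0(\Gr_\K,\mathcal O(e))$, and $x\mapsto I_x$ is a morphism. Choose a word $\mathbf a$ of length divisible by $p$ whose cylinder lies in $\Omega$ and is so small that the reduction $I$ of $I_x$ is constant on it. If $p\mid n$ and $x,f^n(x)$ are in this cylinder, then $Df^n(x)W_x\subset W_{f^n(x)}$. So $Df^n(x)$ pulls $I_{f^n(x)}$ back to $I_x$, since they have the same dimension. Using itineraries beginning with $\mathbf{aa}$ and $\mathbf{aba}$, we see that $I$ is invariant under $A_{\mathbf b}$ for every word $\mathbf b$ of length divisible by $p$.

The eigenvalues of $A_z$ are algebraically independent, so $A_z^p$ generates a Zariski dense subgroup of a maximal torus $T_z\ni A_z$. The stabilizer of $I$ thus contains every $T_z$. Its Lie algebra $\mathfrak g$ is not $\mathfrak{gl}_k$, since $H^0(\Gr,\mathcal O(e))$ is irreducible. In an eigenbasis $(e_i)$ of $A_{z_*}$, the algebra $\mathfrak g$ is spanned by elementary matrices $E_{ij}$. If $E_{ij}\notin\mathfrak g$, then $\operatorname{span}\{e_r:E_{rj}\in\mathfrak g\}$ is a nonzero proper $\mathfrak g$-invariant subspace. It is preserved by the nonscalar matrix $A_{z_*}^{-1}A_{z_*'}=Dg(z_*)^{-1}Dg(z_*')$. This is impossible, because a sum of eigenlines of $A_{z_*}$ is a generic subspace over $\overline{\Q(g)}$.
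\end{proof}

\section{Estimates at infinity}

In this section we construct the open set $\U$ and prove two algebraic properties of its members. Put $\kappa=2^{k-1}(k-1)!$ and $\angle(v,x)=|v\wedge x|/(|v||x|)$. If $P(x,\tau)$ is a polynomial in $x$ with coefficients in $H^0(\Gr,\mathcal O(t))$, we represent planes by decomposable $q$-vectors and set $\|P\|(x,\tau)=|P(x,\tau)|/|\tau|^t$.

\begin{proposition}\label{aux}
There are integers $t,N\geq1$ with $d^N\geq2\kappa$ and, for each $0<q<k$, a nonzero $P\in\Q[\Poly][x]\otimes H^0(\Gr,\mathcal O(t))$ of degree at most $\delta:=4kt$ in $x$ with the following property. For $f\in\Poly(\C)$ and $A>0$, there is $C$ such that $\|P\|(x,\tau)\leq C|x|^{-\delta}$ whenever $|x|\geq C$, $|J_N(x)|\geq A^{-1}|x|^{\deg J_N}$, and $\tau$ contains a vector $v\neq0$ with
$$\angle\big(Df^N(x)v,f^N(x)\big)\leq A|f^N(x)|^{-1/\kappa}.$$
\end{proposition}

\begin{proof}
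Let $t$ be large and let $N$ be minimal with $d^N\geq2\kappa\delta$. Consider the rational vector fields $\xi_a=d^a(Df^a)^{-1}f^a$, so that $\xi_0=x$. We have
$$\eta_a:=\xi_{a+1}-\xi_a=d^a(Df^{a+1})^{-1}\big((d\cdot f-Df\cdot x)\circ f^a\big).$$
By Euler's identity, $d\cdot f-Df\cdot x$ has degree at most $d-1$. Hence $\Delta_{a+1}\eta_a$ is polynomial, of degree at most $\deg\Delta_{a+1}+1-d^a$.

Let $\sigma$ be a variable decomposable $(q-1)$-vector in a coordinate hyperplane. Expand
$$P(x,\xi_N\wedge\sigma)=P\Big(x,\big(x+\textstyle\sum_{a<N}\eta_a\big)\wedge\sigma\Big)=\sum_\beta P_\beta,$$
where $P_\beta$ is homogeneous of degree $\beta_a$ in $\eta_a$. As a rational function of $x$, $P_\beta$ has degree at most $\delta+t-\sum\beta_ad^a$, where degree means that of the numerator minus that of the denominator. Let $R$ be the sum of the $P_\beta$ with $\sum\beta_ad^a<2\delta$, and let
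$$\Delta=\prod_{a<N}\Delta_{a+1}^{\lfloor2\delta/d^a\rfloor},\qquad\deg\Delta\leq2kd\delta N=O(t\log t).$$
Then $\Delta R$ is a polynomial of degree at most $\deg\Delta+\delta+t$. We require its degree to be at most $\deg\Delta+t-\delta$, for each of the $k$ coordinate hyperplanes. This amounts to
$$O\big(t\,(t\log t)^{k-1}\,t^{(q-1)(k-q)}\big)$$
linear conditions over $\Q(\Poly)$, on a space of dimension $\gg t^{k+q(k-q)}$. Since $q<k$, there is a nonzero solution for large $t$. We clear its denominators.

Now let $x$ be as in the statement. Since $J_a$ divides $J_N$, we have $|\Delta_a(x)|\asymp|x|^{\deg\Delta_a}$ for $a\leq N$. Thus $\xi_N=x+O(1)$ and $P(x,\xi_N\wedge\sigma)=O(|x|^{t-\delta}|\sigma|^t)$. Using the hyperplane corresponding to the largest coordinate of $\xi_N$, every plane containing $\xi_N$ can be written as $\xi_N\wedge\sigma$ with $|\xi_N\wedge\sigma|\asymp|x||\sigma|$. So $\|P\|=O(|x|^{-\delta})$ on these planes.

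The matrix $|x|^{1-d^N}Df^N(x)$ and its inverse are bounded, so the hypothesis on $v$ gives $\angle(v,\xi_N)=O(|x|^{-2\delta})$. Therefore $\tau$ is within $O(|x|^{-2\delta})$ of a plane containing $\xi_N$. We conclude since $\|P\|(x,\cdot)$ has Lipschitz constant $O(|x|^\delta)$.
\end{proof}

For each $n$, the endomorphisms of $\P^{k-1}$ of degree $d$ whose $n$-th iterate has all local multiplicities at most $\kappa$ form a Zariski open set. It is nonempty, as observed in \cite[proof of Lemma 5.4.5]{DS09}: it contains the $(k-1)$-st symmetric power of a rational function whose critical points are simple and have disjoint infinite orbits.

We now fix a dense open set $\U\subset\Poly$ such that
\begin{itemize}
\item the conclusion of Proposition \ref{returns} holds on $\U$ for $\mathcal H=\{P=0\}$, for every $q$;
\item for $f\in\U$, the local multiplicities of $f_\infty^{8N\kappa}$, and hence of $f_\infty^N$, are at most $\kappa$.
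\end{itemize}
Intersecting with its Galois conjugates, we may assume $\U$ is defined over $\Q$. For $f\in\U$, an orbit of $f_\infty$ meets $\{J_1=0\}$ at most $\kappa$ times in $8N\kappa$ consecutive steps. So its visits to $\{J_N=0\}$ have upper density at most $1/8$.

\begin{proposition}\label{periodic}
A map $f\in\U(\Qb)$ has no periodic subvariety $Y\subset\A^k$ with $0<\dim Y<k$.
\end{proposition}

\begin{proof}
Suppose $Y$ is one. Let $E$ be a boundary divisor of $Y$ and let $j$ be such that $f^j(E)\not\subset\{J_N=0\}$. We claim that
\begin{equation}\label{claim}
\deg_{E,0}P(f^j,\tau_j)\leq t(qd^j+e_0)-\delta d^j.
\end{equation}
Let $m$ bound the multiplicities of the boundary divisors of the finitely many $Y_n$. Take $i=j+(r+1)N$ with $2^r\geq m$. The map $f^i$ lifts to the normalizations and sends $E$ onto a boundary divisor $E'$ of $Y_i$. At a general point of $E$ the map $E\to E'$ is \'etale. Composing $f^i$ with a local retraction onto $E'$ and taking the fibre through this point, we obtain an analytic arc $\gamma$ transverse to $E$ whose image lies in a smooth arc transverse to $E'$.

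Write $\gamma_n=f^n\circ\gamma$ and let $a_n\in H$ be its centre. Let $\rho_n$ be the largest exponent, possibly infinite, such that $\operatorname{dist}(\pi\gamma_n,a_n)=O(|\gamma_n|^{-\rho_n})$. By construction $\rho_i\geq1/m$. Since $f_\infty^N$ has multiplicity at most $\kappa$ at $a_n$,
$$\operatorname{dist}(\pi\gamma_n,a_n)^\kappa\ll\operatorname{dist}(f_\infty^N\pi\gamma_n,a_{n+N})\ll\operatorname{dist}(\pi\gamma_{n+N},a_{n+N})+|\gamma_n|^{-1}.$$
As $d^N\geq2\kappa$, this gives $\rho_n\geq\min(2\rho_{n+N},1/\kappa)$, and so $\rho_{j+N}\geq1/\kappa$. Differentiating the Laurent series $\gamma_{j+N}$, we get $\angle(\gamma_{j+N}',\gamma_{j+N})=O(|\gamma_{j+N}|^{-1/\kappa})$. Proposition \ref{aux} now applies at $x=\gamma_j$ with $v=\gamma_j'$. Together with \eqref{tau}, it gives \eqref{claim}.

For the other boundary divisors, the left side of \eqref{claim} is at most $t(qd^j+e_0)+\delta d^j$. Their total weight has upper mean in $j$ at most $1/8$. So it is at most $1/4$ for a set of $j$ of lower density at least $1/2$. For large $j$ in this set,
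$$\sum_E\theta_E\deg_{E,0}P(f^j,\tau_j)\leq t(qd^j+e_0)-\delta d^j/2<0.$$
By \eqref{degree}, $P(f^j,\tau_j)$ vanishes on $Y$. The tangent plane at a very general point of $Y(\C)$ then contradicts Proposition \ref{returns}.
\end{proof}

The next proof expands polynomials over the subring generated by the coordinates of an iterate. Related bases were used by Looper \cite{Loo24}.

\begin{proposition}\label{order}
Let $f\in\U(\Qb)$ and let $Y\subset\A^k$ have height zero and positive dimension. For every nonzero form $Q$ and $c>0$, the set $\{n:o_n(Q)\geq c\}$ has density zero.
\end{proposition}

\begin{proof}
We first show that for each $e$,
\begin{equation}\label{generic}
\{n:Y_n\text{ lies in a hypersurface of degree}\leq e\}\ \text{ has density zero.}
\end{equation}
Let $V_e$ be the space of polynomials of degree at most $e$. The subspace vanishing on $Y_n$ is defined over $K$, and it is cut out by evaluation at no more than $\dim V_e$ points with $\h_f\leq1$. It has bounded height, so by Northcott's theorem only finitely many such subspaces occur. It thus suffices to treat one hypersurface over $K$. Suppose it contains $Y_n$ for a set of $n$ of positive upper density. Proposition \ref{noeth}, applied to a point of $Y(\C)$ generic over $\Qb$, gives a proper periodic subvariety containing some $Y_n$. This contradicts Proposition \ref{periodic}.

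Now suppose the proposition fails. Replacing $Q$ by a power, we find a boundary divisor $E$ such that $\deg_{E,n}Q\leq\deg Q-1$ for a set of $n$ of positive upper density. Call these $n$ marked.

Each fibre of $f_\infty^{rN}$ has at least $d^{(k-1)rN}\kappa^{-r}$ points. By \eqref{bezout} and $d^N>\kappa$, there is $l$ such that no fibre of $f_\infty^l$ lies in $\{Q=0\}$. Put $F=f^l$ and $D=d^l$. Let $b_1,\dots,b_{D^k}$ be a homogeneous basis of $\C[x]$ over the subring generated by the coordinates of $f_+^l$. By induction on the degree, every polynomial is uniquely of the form
$$R=\sum_ib_i\cdot(R_i\circ F),\qquad\deg b_i+D\deg R_i\leq\deg R.$$
Let $c_n(e,M)$ be the maximum, over real $e'\leq e$, of the codimension of $\{R\in V_{e'}:\deg_{E,n}R\leq e'-M\}$ in $V_{e'}$. For $R\in V_{De}$, we have $R_i\in V_{e_i}$ with $e_i=e-\deg b_i/D$. Since $\deg_{E,n}(R_i\circ F)=D\deg_{E,n+l}R_i$, we get
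\begin{equation}\label{rec1}
c_n(De,DM)\leq D^k\,c_{n+l}(e,M).
\end{equation}
If $n$ is marked and $M$ is a positive integer, we claim that
\begin{equation}\label{rec2}
c_n(De,DM)\leq(D^k-1)\,c_{n+l}(e+M\deg Q,M).
\end{equation}
Write $Q^{DM}=\sum b_i\cdot(a_i\circ F)$, where $\deg a_i\leq s_i:=M\deg Q-\deg b_i/D$. The parts of degree $s_i$ of the $a_i$ have no common zero on $H$, since $Q$ would vanish on the fibre of $f^l_\infty$ over it. After renumbering, we thus have $\deg_{E,n+l}a_1=s_1$. For $R\in V_{De}$,
$$(a_1\circ F)\,R=(R_1\circ F)\,Q^{DM}+\sum_{i\geq2}b_i\cdot\big((a_1R_i-a_iR_1)\circ F\big).$$
The first term on the right has $\deg_{E,n}\leq D(e+s_1-M)$. The same holds for the other terms if each $a_1R_i-a_iR_1\in V_{e_i+s_1}$ has $\deg_{E,n+l}\leq e_i+s_1-M$. In that case $\deg_{E,n}R\leq De-DM$, which proves \eqref{rec2}.

There is $\eps>0$ such that for every $r$, the $n$ for which at least $\eps r$ of $n,n+l,\dots,n+(r-1)l$ are marked have positive upper density. For these $n$, iterating \eqref{rec1} and \eqref{rec2} gives
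$$c_n(D^r,D^r)\leq D^{kr}(1-D^{-k})^{\eps r}\dim V_{1+r\deg Q}=o(D^{kr}).$$
Fix $r$ large and put $e=\theta_ED^r/3$. Then $\dim V_e$ exceeds this bound, so some nonzero $R\in V_e$ satisfies $\deg_{E,n}R\leq e-D^r<-e/\theta_E$. By \eqref{degree}, $R$ vanishes on $Y_n$. This contradicts \eqref{generic}.
\end{proof}

\section{Proofs of main theorems}

Both theorems follow from the next statement.

\begin{theorem}\label{main}
If $f\in\U(\Qb)$, then no irreducible $Y\subset\A^k$ of dimension $0<q<k$ has height zero.
\end{theorem}

\begin{proof}
Suppose that $Y$ has height zero. Let $\wt\nu_{n,s}$ be the lift of $\nu_{n,s}$ by $x\mapsto(x,T_xY_n)$, so that $\wt f_*\wt\nu_{n,s}=\wt\nu_{n+1,ds}$. Fix a smooth $\chi\geq0$ supported in $[1,2]$ with integral $1$. Along a subsequence of integers $T\to\infty$, the limits
$$\wt\nu_j=\lim\frac1T\sum_{n<T}\int\chi(s)\,\wt\nu_{n,d^js}\,ds$$
exist for all $j\geq0$. They are probability measures on $\{d^j\leq G\leq2d^j\}\times\Gr$. Their projections $\nu_j$ to $\C^k$ satisfy $f_*\nu_j=\nu_{j+1}$. We write $x_j=f^j(x)$.

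\emph{Step 1: $\nu_j\to\mu$ on $\P^k$.} Given $\phi$ and $\eps$, take $\eta$ and $Q$, of degree $e$, as in (c). On $\{G=s\}$ we have $\log|Q|-eG\leq\log\|Q\|_{v_0}\circ\pi+e\,\alpha(s)$. Propositions \ref{arith} and \ref{order} therefore give, for large $j$,
$$\eta\Big(\int\phi\circ\pi\,d\nu_j-\int\phi\,d\mu+\eps\Big)\geq-(C+1)\,e\,\alpha(d^j).$$
Let $j\to\infty$ and then $\eps\to0$, and do the same for $-\phi$. This proves the convergence.

Let $R$ be any nonzero polynomial and $u=\log|R|-G\deg R$, extended to $\P^k$. This function is bounded above and $\mu$-integrable. By Proposition \ref{jensen}(1) applied to $\max(\log|R|,G\deg R-A)$, the integral $\int\max(u,-A)\,d\nu_j$ is nonincreasing in $j$. Letting $j\to\infty$ and then $A\to\infty$, we obtain
\begin{equation}\label{log}
\int u\,d\nu_j\geq\int u\,d\mu>-\infty\qquad\text{for all }j.
\end{equation}
In particular $\nu_j$ charges no hypersurface. So $\wt f$ is continuous $\wt\nu_j$-almost everywhere and $\wt f_*\wt\nu_j=\wt\nu_{j+1}$. By \eqref{log} and Borel--Cantelli, for $\nu_0$-almost every $x$,
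\begin{equation}\label{BC}
R(x_j)\neq0\ \text{ for all }j,\qquad|R(x_j)|\geq\exp(-j^2)|x_j|^{\deg R}\ \text{ for large }j.
\end{equation}
Finally, \eqref{log} and the weak convergence give
\begin{equation}\label{UI}
\lim_{A\to\infty}\limsup_{j\to\infty}\int\big(\max(u,-A)-u\big)\,d\nu_j=0.
\end{equation}

\emph{Step 2: expansion along $H$.} The measure $\mu$ is mixing and its Lyapunov exponents are positive \cite{BD99}. So there is $l$ such that $\varphi=-\log\|(Df_\infty^l)^{-1}\|$, computed in the Fubini--Study metric, satisfies $\int\varphi\,d\mu>0$. We claim that
\begin{equation}\label{birk}
\frac1n\sum_{i<n}\varphi(\pi x_{il})\longrightarrow\int\varphi\,d\mu\quad\text{in }L^1(\nu_0).
\end{equation}
The function $\varphi$ is bounded above and $\varphi\circ\pi\geq\log|J_l|-G\deg J_l-O(1)$. By \eqref{log} and \eqref{UI}, it is enough to prove \eqref{birk} for the continuous functions $\phi=\max(\varphi,-A)$. For fixed $r$, Step 1 shows that as $j\to\infty$,
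$$\int\Big|\frac1r\sum_{i<r}\phi\circ\pi\circ f^{il}-\int\phi\,d\mu\Big|\,d\nu_j\longrightarrow\int\Big|\frac1r\sum_{i<r}\phi\circ f_\infty^{il}-\int\phi\,d\mu\Big|\,d\mu.$$
The right side tends to $0$ with $1/r$ by the ergodic theorem. Cutting the sum into blocks of length $r$ proves the claim. Along a subsequence, \eqref{birk} holds almost everywhere.

\emph{Step 3: for $\wt\nu_0$-almost every $(x,\tau)$, some nonzero $v\in\tau$ satisfies $|Df^i(x)v|_\omega=O(i)$.} Consider the increasing sequence of continuous functions
$$F_r(x,\tau)=\min_{v\in\tau,\ |v|_\omega=1}\ \sum_{i=1}^ri^{-2}|Df^i(x)v|_\omega^2.$$
On the smooth locus of $Y_n$, which carries $\Theta_n$, we have $F_r\,\omega\leq\sum_{i\leq r}i^{-2}(f^i)^*\omega$. Proposition \ref{jensen}(2) then gives $\int_{\{G\geq1\}}F_r\,\omega\wedge\Theta_n\leq C$, uniformly in $r$ and $n$.

Apply the chain rule to $\int\chi(s)\max(G,s)\,ds$. Since $dd^cG\wedge\Theta_n=0$ on $\{G>0\}$, we get for every $i$
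\begin{align*}
\int\chi(s)\,\nu_{n,s}\,ds&=\chi(G)\,dG\wedge d^cG\wedge\Theta_n\\
&\leq2\chi(G)\big(dg_i\wedge d^cg_i+d(G-g_i)\wedge d^c(G-g_i)\big)\wedge\Theta_n.
\end{align*}
On $\{G\leq2\}$ the form $dg_i\wedge d^cg_i$ is bounded by a multiple of $\omega$. Using Proposition \ref{jensen}(2) again and passing to the limit on the open set $\{F_r>A\}$, we find
$$\wt\nu_0(F_r>A)\leq C_i/A+Cd^{-i},$$
with constants independent of $r$ and $A$. Letting $r$, $A$ and $i$ tend to infinity in this order shows that $\sup_rF_r<\infty$ almost everywhere. Compactness of the unit sphere of $\tau$ gives $v$.

\emph{Step 4: this vector becomes nearly radial.} Take $(x,\tau,v)$ as in Step 3, with $x$ satisfying \eqref{BC} for $\Delta_1$ and $J_l$, and \eqref{birk} along a subsequence. Put
$$v_j=Df^j(x)v,\qquad a_j=|D\pi(x_j)v_j|=\frac{|x_j\wedge v_j|}{|x_j|^2},\qquad b_j=\frac{|v_j|}{|x_j|}.$$
Then $a_j=O(j)$. By \eqref{BC}, $\exp(-j^2)\,b_j\ll b_{j+1}\ll b_j$, so $\exp(-j^3)\leq b_j\leq C^j$ for large $j$. Comparing $f^l$ with $f_+^l$ gives
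$$a_{j+l}\geq\exp(\varphi(\pi x_j))\,a_j-C\,b_j/|x_j|.$$
From now on in this step, all indices are large multiples of $l$. Iterating the last inequality, we get for $n>j$
$$a_j\leq a_n\exp\Big(-\sum_{j\leq i<n}\varphi(\pi x_i)\Big)+C\sum_{j\leq r<n}\frac{b_r}{|x_r|}\exp\Big(-\sum_{j\leq i\leq r}\varphi(\pi x_i)\Big).$$
The first term tends to $0$ along a subsequence of $n$, by Step 2. Since $\varphi(\pi x_i)\geq-i^2-O(1)$, we deduce that $a_j\leq\sum_{r\geq j}\exp(r^3)/|x_r|$. As $\log|x_r|=d^rG(x)+O(1)$ and $\kappa\geq2$, it follows that
\begin{equation}\label{radial}
\angle(v_j,x_j)=a_j/b_j\leq|x_j|^{-1/\kappa}\qquad\text{for all large }j\in l\mathbb N.
\end{equation}

\emph{Step 5: conclusion.} Let $P$ be given by Proposition \ref{aux} and put $\psi_j=\max(\log\|P\|,-\delta d^j)$. Let $j\to\infty$ with $j+N\in l\mathbb N$. The measure $\mu$ does not charge $\{J_N=0\}$. So by Step 1, \eqref{radial} and Proposition \ref{aux}, for every $\eps>0$ and large $j$ we have $\psi_j\leq-\delta d^j+O_\eps(1)$ outside a set of $\wt\nu_j$-measure at most $\eps$. On the whole support of $\wt\nu_j$ we have $\psi_j\leq2\delta d^j+O(1)$. Thus
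\begin{equation}\label{upper}
d^{-j}\int\psi_j\,d\wt\nu_j\longrightarrow-\delta.
\end{equation}
On the other hand, on $Y$ we have
$$\psi_j(f^n,\tau_n)=\max\big(\log|P(f^n,\tau_n)|,\ t\log|\tau_n|-\delta d^j\big)-t\log|\tau_n|.$$
Fix $i\leq j$. Apply Proposition \ref{jensen}(1) to these two plurisubharmonic functions, between the levels $d^{i-n}s$ and $d^{j-n}s$. Using \eqref{tau} and averaging over $s$ and $n$, we obtain
$$\int\psi_j\,d\wt\nu_j\geq\int\psi_j\,d\wt\nu_i-2qt\,d^j.$$
By dominated convergence, $d^{-j}\int\psi_j\,d\wt\nu_i\to-\delta\,\wt\nu_i(P=0)$ as $j\to\infty$. Since $2qt\leq\delta/2$, \eqref{upper} gives $\wt\nu_i(P=0)\geq1/2$ for every $i$.

By Fatou's lemma, for a set of $(x,\tau)$ of positive $\wt\nu_0$-measure, the orbit visits $\{P=0\}$ with upper density at least $1/2$. These $x$ satisfy $G(x)\geq1$, so they are not preperiodic. This contradicts Proposition \ref{returns}.
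\end{proof}

\begin{proof}[Proof of Theorem \ref{Bog}]
The Zariski closure of $\{x\in Y(\Qb):\h_f(x)\leq\eps\}$ is independent of $\eps$ for small $\eps$. Its components have height zero, so they are points by Theorem \ref{main}.
\end{proof}

To pass to complex maps we specialize, using Moriwaki heights.

\begin{proof}[Proof of Theorem \ref{MM}]
Otherwise, some irreducible $Y\subset\A^k_\C$ of dimension $0<q<k$ has dense preperiodic points for some $f\in\U(\C)$. Let $F$ be a finitely generated field of definition, of transcendence degree $b$. Choose a normal affine variety $B$ over $\Q$ with function field $F$, over which $f$ spreads out to a morphism $B\to\U$ and $\overline Y$ to a flat family of geometrically integral varieties not contained in $H$. Take a finite surjection $p:B\to\A^b$ and a point $z\in p^{-1}(0)$.

Let $\mathcal B$ be the normalization of $\P^b_{\mathbb Z}$ in $F$, and let $\overline M$ be the pullback of $\mathcal O(1)$ with the metric defining the Weil height. It is nef, with $\overline M^{b+1}=0$ and $M_\Q^b>0$. Let $\mathcal Y_n$ be the closure of the graph of $f^n|_Y$ in $\mathcal B\times\P^k\times\P^k$. Let $\overline A_n$ be the pullback of $\mathcal O(1)$, with the Fubini--Study metric, from the last factor.

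Preperiodic points have bounded Moriwaki height with respect to $\overline M$, so the essential minimum of $\overline A_n$ on $Y$ is bounded independently of $n$. By the fundamental inequality (\cite[Corollary 5.2]{Mor00}, \cite[Section 5.3]{YZ21}), this essential minimum is at least
$$\frac{\overline A_n^{q+1}\cdot\overline M^b\cdot\mathcal Y_n}{(q+1)\,d^{qn}\deg Y}.$$
So the numerator is $O(d^{qn})$. The $b$ coordinates of $p$ are sections of $\overline M$ of norm at most $1$. Intersect with them successively, keeping each time a component containing the fibre $\overline Y_z$. By nefness all discarded terms are nonnegative, and so $\overline A_n^{q+1}\cdot\overline Y_z=O(d^{qn})$. Dividing by $d^{(q+1)n}$ and letting $n\to\infty$ shows that $Y_z$ has height zero for $f_z\in\U(\Qb)$. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
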